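\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\En}{\mathcal{E}}
\numberwithin{equation}{section}

\begin{document}

\title{Fluctuations of longest convex chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_n$ be the length of a longest convex chain among $n$ uniform
random points of a triangle. Ambrus and B\'ar\'any proved that
$\E L_n\sim\al n^{1/3}$ and that $L_n$ fluctuates by at most
$n^{1/6+o(1)}$. We show that the exponent $1/6$ is not the true one:
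$L_n-\al n^{1/3}$ has order at most $n^{1/6-\delta}$ for some
$\delta>0$. We relate the fluctuation exponent to the distance of the
longest chains from their limit shape. We also show that the
Baik--Deift--Johansson theorem does not carry over to convex chains: no
rescaling of $L_n-\al n^{1/3}$ converges to a Tracy--Widom law, or to a
Gaussian law.
\end{abstract}

\maketitle

\section{Introduction and results}\label{intro}

Fix a triangle $T$ with vertices $p_0,p_1,p_2$, and let $X_n$ consist of
$n$ independent uniform points of $T$. We call $Y\subset X_n$ a
{\sl convex chain} if every point of $Y\cup\{p_0,p_2\}$ is a vertex of
the convex hull of this set. Joining the points in order gives a
polygonal path $C(Y)$ from $p_0$ to $p_2$. Let $L_n$ be the largest
cardinality of a convex chain. Let $\Gamma\subset T$ be the parabola arc
that touches $p_0p_1$ at $p_0$ and $p_1p_2$ at $p_2$, and let $D_n$ be
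the maximum, over all longest chains $Y$, of the Hausdorff distance
between $C(Y)$ and $\Gamma$.

Ambrus and B\'ar\'any \cite{AB} proved that $n^{-1/3}\E L_n$ tends to a
positive constant $\al$ and that, with high probability,
\[
|L_n-\E L_n|=O\big(n^{1/6}\sqrt{\log n}\,\big),\qquad
D_n=O\big(n^{-1/12}(\log n)^{1/4}\big).
\]
Bates and Sen \cite{BS} recently extended the law of large numbers and
the limit shape to non-uniform samples. Their fluctuation bound is again
$n^{1/6+o(1)}$, the square root of the mean, and they point out that a
theory of the fluctuations is missing. Our first result lowers the
exponent. It also gives a rate of convergence for the expectation.

\begin{theorem}\label{main}
There are constants $\delta>0$ and $C$ such that for all $n\ge1$ and
$x\ge0$,
\[
\PP\big(|L_n-\al n^{1/3}|>x\,n^{1/6-\delta}\big)\le Ce^{-x}.
\]
In particular, $\Var L_n=O(n^{1/3-2\delta})$ and
$\E L_n=\al n^{1/3}+O(n^{1/6-\delta})$.
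\end{theorem}

Define the exponents of length and of distance by
\[
\theta=\limsup_{n\to\infty}\frac{\log(1+\Var L_n)}{2\log n},\qquad
\zeta=\inf\{z:\PP(D_n>n^z)\to0\}.
\]
By Theorem~\ref{main}, $0\le\theta<1/6$. The next theorem says that
$\theta$ controls the tails, the error in the expectation, and the
convergence to the limit shape.

\begin{theorem}\label{shape}
For every $\theta'\in(\theta,1/6]$ there are $c,C>0$ such that for all
$n\ge1$ and $x\ge0$,
\begin{align}
\PP\big(|L_n-\al n^{1/3}|>x\,n^{\theta'}\big)&\le Ce^{-x},\label{tails}\\
\PP\big(D_n>x\,n^{\theta'/2-1/6}\big)&\le Ce^{-cx^2}.\label{dist}
\end{align}
Thus $\zeta\le\theta/2-1/6<-1/12$. If $\theta>0$, then
$\zeta=\theta/2-1/6$.
\end{theorem}

The longest increasing subsequence of a random permutation, centred at
$2\sqrt n$ and rescaled, converges to a Tracy--Widom law \cite{BDJ}. It
is natural to ask whether $L_n$ behaves in the same way. It does not,
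because its lower tail is too thin.

\begin{theorem}\label{law}
Suppose that $b_n>0$ and that $(L_n-a_n)/b_n$ converges in distribution
to a non-constant random variable $\La$. Assume that
\begin{enumerate}
\item[(i)] for some $\eps>0$, $b_n\ge n^\eps$ for infinitely many $n$; or
\item[(ii)] $a_n=\al n^{1/3}$ and $\La$ is unbounded above.
\end{enumerate}
Then $\theta>0$, and for every $0<\gamma<3/(1-3\theta)$ we have
$\PP(\La<-x)\le\exp(-x^\gamma)$ for all large $x$.
\end{theorem}

Here $\gamma$ can be taken larger than $3$. Both tails of a Gaussian
law, and both tails of a Tracy--Widom law with any parameter
\cite{RRV}, are at least $\exp(-Cx^3)$ for large $x$. This gives the
following.

\begin{corollary}\label{notw}
There is no sequence $b_n>0$ for which $(L_n-\al n^{1/3})/b_n$ converges
to a non-degenerate affine image of a Gaussian or Tracy--Widom law. With
any other centring, such a limit is impossible unless $b_n\le n^{o(1)}$.
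\end{corollary}

The proof of Theorem~\ref{main} is by compactness and gives no numerical
value of $\delta$. We do not prove that $\theta>0$ or that a limit law
exists, and we do not decide the conjecture $\al=3$ of \cite{AB}.

The closest result to Theorem~\ref{main} is the power saving of Basu,
Sidoravicius and Sly \cite{BSS3} for the variance in rotationally
invariant first passage percolation; see also Armstrong and Bou-Rabee
\cite{ABR}. That setting does not include convex chains. Two chains can
be joined only if their directions fit, so we have to work in a
three-dimensional space of points with directions, while the randomness
lives in the plane.

Several of our tools are borrowed. Working at record scales is an idea
of \cite{BSS2}, moving endpoints outwards (Section~\ref{subtri}) comes
from \cite{BSS1}, and the path counting follows Alexander \cite{Al} and
the theory of greedy lattice animals \cite{CGGK}. Averaging over
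translations is due to Benjamini, Kalai and Schramm \cite{BKS}. The
reduction in Section~\ref{conc} is a finite version of the principle
that a noise with finite spectral sets is generated by its first chaos,
see \cite{Ts}. The relation between $\theta$ and $\zeta$ is the
counterpart of the KPZ relation \cite{NP,Ch}; in physics the same
relation is predicted for stiff lines in a random medium \cite{BK}.
Disjoint tubes are used to estimate lower tails in \cite{GH}.

\section{Preliminaries}\label{prelim}

The letters $c,C$ denote positive constants that may change from line to
line. In Sections~\ref{prelim} and~\ref{subtri} they are absolute. We
write $\|\xi\|_p$ for the $L^p$ norm of a random variable, and
\[
\|\xi\|=\inf\{u>0:\E e^{|\xi|/u}\le2\}.
\]
This is a norm. It satisfies $\E|\xi|\le\|\xi\|$ and
$\PP(|\xi|>x\|\xi\|)\le2e^{-x}$. Conversely, an exponential tail on the
scale $u$ gives $\|\xi\|\le Cu$.

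Let $\Pi$ be a Poisson process of intensity one in the plane. Let $L(t)$
be the length of a longest convex chain of $\Pi$ in a triangle of area
$t^3/8$. By affine invariance its law depends on $t$ only. Put
\[
\ka=\al/2,\qquad Z(t)=L(t)-\ka t,\qquad
\sigma(t)=\max\Big(1,\sup_{\tau\le t}\|Z(\tau)\|\Big).
\]
By \cite[Section 4]{AB}, $1/3<\ka<2$. The probability that $k$ uniform
points form a convex chain is $2^k/(k!(k+1)!)$ \cite{BRSZ}. Hence
$\PP(L(t)\ge k)\le(t^3/4)^k/k!^3\le e^{-k}$ for $k\ge3t$, and so
\begin{equation}\label{crude}
\PP(L(t)>3t+x)\le e^{-x}\qquad(x\ge0).
\end{equation}

To compare the two models, let $X_1\subset X_2\subset\cdots$ be the
initial segments of one sequence of uniform points. Let $N$ be an
independent Poisson variable of mean $t^3/8$, so that $L_N$ has the law
of $L(t)$. Passing to a random subset shows that $\E L_n/n$ is
non-increasing. Therefore
\begin{equation}\label{couple}
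\PP(L_N\ne L_n)\le\frac{\E|N-n|}{n}\,\E L_n=O(n^{-1/6})
\quad\text{if }n=\lfloor t^3/8\rfloor .
\end{equation}
If $t=2n^{1/3}$, both $N\ge n$ and $N\le n$ have probability at least
$c$. By monotonicity,
\begin{equation}\label{transfer}
\PP(|L_n-\al n^{1/3}|>x)\le C\,\PP(|Z(t)|>x).
\end{equation}
The results of \cite{AB} and \eqref{couple} give $Z(t)/t\to0$ in
probability. Together with \eqref{crude} this shows that
\begin{equation}\label{sublin}
\sigma(t)\le C(1+t),\qquad\sigma(t)=o(t).
\end{equation}

A {\sl state} $s=(x,y,p)$ stands for the point $(x,x^2/2+y)$ together
with the slope $x+p$. Let $s'=(x',y',p')$ with $\ell=x'-x>0$, and set
\[
A=\frac{y'-y}{\ell}-p,\quad B=p'-\frac{y'-y}{\ell},\quad
\rho=|A|+|B|,\quad a=\frac\ell2+A,\quad b=\frac\ell2+B.
\]
A {\sl path} from $s$ to $s'$ is a continuous convex function $f$ on
$[x,x']$ whose graph joins the two points and whose slopes lie in
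$[x+p,x'+p']$. Paths exist if and only if $a,b\ge0$, and then we call
the pair {\sl admissible}. They lie in the triangle bounded by the chord
and the two lines given by $s$ and $s'$. Its area is $\tau^3/8$, where
\[
\tau=\tau(s,s')=\Big(\frac{4\ell^2ab}{a+b}\Big)^{1/3}
\]
($\tau=0$ if $a=b=0$). Let $L(s,s')$ be the largest number of points of
$\Pi$, with abscissa in $(x,x']$, on the graph of a path. For a fixed
pair it has the law of $L(\tau)$. Define further
\[
Z(s,s')=L(s,s')-\ka\tau,\qquad Q(s,s')=\ell+\frac{p'-p}3-\tau,
\]
\[
H(s,s')=Z(s,s')-\ka Q(s,s')=L(s,s')-\ka\Big(\ell+\frac{p'-p}3\Big).
\]
For a single path, $H(f)$ is given by the last expression with the
number of points on $f$ in place of $L(s,s')$.

Paths can be concatenated, so $L$ and $H$ are superadditive; for
instance, $H(s,s'')\ge H(s,s')+H(s',s'')$. Blaschke's theorem
\cite[Theorem 2.1]{AB} says that $\tau$ is superadditive as well, and
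that it is additive for states lying in order on a parabola arc and
tangent to it. Thus $Q$ is subadditive. We regard $Q$ as the cost of
bending.

\begin{lemma}\label{cost}
For every admissible pair,
\[
\frac{c\rho^2}{\ell+\rho}\le Q\le\frac{C\rho^2}{\ell+\rho}.
\]
If $\rho\le\ell/4$, the gradient of $Q$ in $(A,B)$ has length at most
$C\rho/\ell$. If $\tau>8\ell$, then $\PP(H+\ka Q/2>x)\le e^{-x}$ for
$x\ge0$.
\end{lemma}

\begin{proof}
We have $Q=(2\ell+a+b)/3-\tau$ and $\tau^3\le\ell^2(a+b)$. By the
inequality of the means, $Q\ge0$, with equality only for $A=B=0$. For
the first two claims we may take $\ell=1$, by homogeneity. Then $Q$ is
smooth for $\rho<1/2$, it equals $(A-B)^2/3+(A+B)^2/9+O(\rho^3)$ near
the origin, and $Q\sim\rho/3$ as $\rho\to\infty$. Both claims follow. If
$\tau>8\ell$, then $\tau+Q\ge\tau^3/(3\ell^2)\ge21\tau$. Hence
$H+\ka Q/2\le L-3\tau$, and \eqref{crude} applies.
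\end{proof}

From now on $L(t)=L((0,0,0),(t,0,0))$, and a {\sl path over $[0,t]$} is
a path between these two states. Thus $Z(t)=\max_fH(f)$. We write
$y_f(x)=f(x)-x^2/2$. The state of $f$ at an interior point $x$ is
$(x,y_f(x),y_f'(x+))$. We denote by $f^*$ the polygonal path of a
longest chain, chosen by a fixed rule. A {\sl slab} is the vertical
strip above an interval, and we identify it with this interval.

\section{Subtriangles}\label{subtri}

An optimal path picks its subtriangles after seeing the points. So we
need estimates that hold for many subtriangles at once.

By \eqref{sublin} we can fix $C_0$ with $\sigma(24\ell)\le C_0\ell$ for
all $\ell\ge1$. Suppose that
\[
\ell\ge1,\qquad\sigma(24\ell)\le u\le C_0\ell,\qquad v=\eta\sqrt{u\ell},
\]
where $\eta>0$ is a small absolute constant. In particular we require
$\eta\ell+3v\le\ell/8$. Partition the states with a given abscissa into
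{\sl cells} by a grid of mesh $\ell v$ in $y$ and $v$ in $p$.

Consider two cells at horizontal distance $m\ge\ell$, with centres
$\bar s,\bar s'$, and put $d=\rho(\bar s,\bar s')/v$. For states $s,s'$
in these cells, $|\rho(s,s')-dv|\le3v$. Given the first cell,
\begin{equation}\label{count}
\text{at most $C(m/\ell)(k+1)^2$ second cells have $d\le k$.}
\end{equation}
Suprema over a pair of cells are taken over the admissible pairs in
them. Pairs of cells containing no admissible pair are ignored.

Extend the centres outwards to the states
\[
s_-=(\bar x-\ell,\ \bar y-\ell\bar p,\ \bar p),\qquad
s_+=(\bar x'+\ell,\ \bar y'+\ell\bar p',\ \bar p').
\]
This leaves $A+B$ unchanged and multiplies $A-B$ by $m/(m+2\ell)$. Since
$\rho=\max(|A+B|,|A-B|)$,
\begin{equation}\label{rhoext}
dv/3\le\rho(s_-,s_+)\le dv .
\end{equation}

\begin{lemma}\label{cells}
For every pair of cells and every real $z$,
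\begin{equation}\label{back}
\PP\big(\sup H(s,s')>z+Cu\big)\le2\,\PP\big(H(s_-,s_+)>z\big).
\end{equation}
If $m=\ell$, then
\begin{equation}\label{cellH}
\big\|\big(\sup\,(H+cQ)(s,s')+cud\big)_+\big\|\le Cu.
\end{equation}
If $m=\ell$ and $dv\le\eta\ell$, then
\begin{equation}\label{cellZ}
\big\|\big(\sup Z(s,s')\big)_+\big\|\le Cu.
\end{equation}
\end{lemma}

\begin{proof}
For $s,s'$ in the cells, the outer pairs $(s_-,s)$ and $(s',s_+)$ have
$\rho\le2v$. So they are admissible, with $\tau\le2\ell$ and $Q\le Cu$.
Condition on the points in the slab between the cells, and choose any
admissible $s,s'$ depending on these points. The outer slabs are
independent of this choice. Hence, with conditional probability at least
$1-4e^{-3}>1/2$, both outer pairs have $Z\ge-3u$, and then
\begin{equation}\label{three}
L(s_-,s_+)\ge L(s,s')+\ka\tau(s_-,s)+\ka\tau(s',s_+)-6u.
\end{equation}
This implies $H(s_-,s_+)\ge H(s,s')-Cu$, which proves \eqref{back}.

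Let $m=\ell$ and $Q_0=Q(s_-,s_+)$. Then
$\|(H(s_-,s_+)+\ka Q_0/2)_+\|\le Cu$. This follows from the choice of
$u$ if $\tau(s_-,s_+)\le24\ell$, and from Lemma~\ref{cost} otherwise.
The function $\varphi(\rho)=\rho^2/(\ell+\rho)$ is increasing and
convex, with $\varphi(0)=0$, $\varphi(2\rho)\le4\varphi(\rho)$ and
$cu\le\varphi(v)\le Cu$. So Lemma~\ref{cost} and \eqref{rhoext} give
\begin{equation}\label{dQ}
ud\le C\big(Q(s,s')+u\big),\qquad Q(s,s')\le C(Q_0+u).
\end{equation}
Now \eqref{cellH} follows from \eqref{back}.

For \eqref{cellZ} we use a different extension. Continue the parabola
that is tangent to $\bar s$ and $\bar s'$, and let $s_-,s_+$ be its
states at the abscissae $\bar x-\ell$ and $\bar x'+\ell$. The function
\[
g(s,s')=\tau(s_-,s_+)-\tau(s_-,s)-\tau(s,s')-\tau(s',s_+)
\]
is non-negative and vanishes at the centres. Move $\bar s$ to $(0,0,0)$
by a translation and a vertical shear, and divide $x,y,p$ by
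$\ell,\ell^2,\ell$. This divides $\tau$ by $\ell$. All the states
involved are now within $O(\eta)$ of the states $(i,0,0)$,
$-1\le i\le2$. For small $\eta$ the second derivatives of $g$ are
bounded there. Taylor's formula at the minimum gives
$g\le C\ell(v/\ell)^2\le Cu$ in the original units. As before,
\eqref{three} holds with conditional probability at least $1/2$, and now
it implies $Z(s_-,s_+)\ge Z(s,s')-Cu$. Since $\tau(s_-,s_+)\le4\ell$, we
obtain \eqref{cellZ}.
\end{proof}

Let $K\le t$ be a positive integer, $\ell=t/K$ and $u=\sigma(24\ell)$.
For a path $f$ over $[0,t]$ with states $s_j$ at the abscissae $j\ell$,
put
\[
\En_K(f)=\sum_{j=1}^KQ(s_{j-1},s_j).
\]
Subadditivity gives $\En_K\le\En_{2K}$. We write $d_j$ for the value of
$d$ for the cells of $s_{j-1}$ and $s_j$.

\begin{lemma}\label{energy}
For $x\ge0$, each of the events
\[
\sup_f\big(H(f)+c\,\En_K(f)\big)>Cu(K+x),\qquad Z(t)<-Cu(K+x)
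\]
has probability at most $e^{-x}$. Consequently $\|\En_K(f^*)\|\le CKu$.
\end{lemma}

\begin{proof}
We have $H(f)\le\sum_jH(s_{j-1},s_j)$, and different slabs are
independent. Sum over all sequences of cells that start at the cell of
$(0,0,0)$. By \eqref{cellH} and \eqref{count},
\[
\E\exp\Big(\frac1{Cu}\sup_f\big(H(f)+c\,\En_K(f)\big)\Big)
\le\sum\prod_{j=1}^K2e^{-cd_j/C}\le e^{C'K}.
\]
Markov's inequality gives the first bound. For the second, pass through
the states $(j\ell,0,0)$. Then $Z(t)$ is at least a sum of $K$
independent copies of $Z(\ell)$, so $\E e^{-Z(t)/u}\le2^K$. The last
claim follows since $H(f^*)=Z(t)$.
\end{proof}

Call a pair of cells at distance $\ell$ {\sl near} if $dv\le\eta\ell$.
Put $V=u^{-1}(\sup Z)_+$ for a near pair, and $V=0$ otherwise. Let $V_j$
be the value of $V$ for the $j$th pair of cells of $f^*$.

\begin{lemma}\label{animal}
We have $\E\sum_jV_j^4\le CK$ and $\E\max_jV_j^4\le C\log^4(2K)$.
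\end{lemma}

\begin{proof}
Take a sequence of cells starting at the cell of $(0,0,0)$, and indices
$0=j_0<j_1<\dots<j_k\le K$. For $1\le i\le k$ record the index $j_i$,
the $j_i$th pair of cells, and the integer
\[
n_i=j_i-j_{i-1}+\Big\lceil\sum_{j_{i-1}<j\le j_i}d_j\Big\rceil .
\]
Between the steps $j_{i-1}$ and $j_i$, the $p$-coordinate of the centres
changes by at most $n_iv$. The $y$-coordinate stays within
$Cn_i^2\ell v$ of its linear extrapolation from step $j_{i-1}$. So,
given $n_i$ and the earlier entries, there are at most
$Cn_i\cdot n_i^3\cdot n_i^3$ possibilities for the $i$th entry.

Let $V^1,\dots,V^k$ be the values of $V$ on the recorded pairs. For a
fixed record they are independent. By \eqref{cellZ}, for a large
constant $C_1$ the sum
\[
\Sigma=\sum_{k\ge1}C_1^{-k}\sum_{\text{records}}\
\prod_{i=1}^kn_i^{-9}e^{V^i/C_1}
\]
has expectation at most $1$. Apply this to the record of the $k$ largest
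values $V_j$ along $f^*$. Here $\sum_in_i\le S:=2K+\sum_jd_j$. By
concavity of the logarithm, the $k$th largest $V_j$ is at most
\[
C\big(1+\log_+\Sigma+\log(S/K)+\log(K/k)\big).
\]
We have $\|\log_+\Sigma\|\le C$, and $\|S/K\|\le C$ by \eqref{dQ} and
Lemma~\ref{energy}. Since $\sum_{k\le K}\log^4(K/k)\le CK$, both claims
follow.
\end{proof}

\section{Regular scales}\label{regular}

Let $0<\be\le1/2$. A pair $(t,U)$ with $t\ge1$ is {\sl $\be$-regular} if
\[
\sigma(rt)\le r^\be U\qquad\text{for }1/t\le r\le1.
\]
Then $U\ge t^\be$. We always write
\[
W=\sqrt{Ut^3}.
\]
By Lemma~\ref{cost}, this is the vertical displacement whose cost has
order $U$. A {\sl $\be$-regular sequence} is a sequence of $\be$-regular
pairs with $t\to\infty$ and $U/t\to0$. It is {\sl sharp} if in addition
$\|Z(t)\|\ge U/2$. We suppress the index of the sequence, and $o(1)$
refers to the limit along it. Constants may now depend on $\be$.

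\begin{lemma}\label{records}
If $\sigma(t)/t^\be$ is unbounded on $[1,\infty)$, then there is a sharp
$\be$-regular sequence.
\end{lemma}

\begin{proof}
The number $M=\sup_{1\le t\le R}\|Z(t)\|/t^\be$ is finite and tends to
infinity with $R$. Once $M\ge\sigma(1)$, choose $t\in[1,R]$ with
$\|Z(t)\|\ge Mt^\be/2$, and put $U=Mt^\be$. This pair is $\be$-regular.
By \eqref{sublin}, $t\to\infty$ and $U\le2\sigma(t)=o(t)$ as
$R\to\infty$.
\end{proof}

\begin{lemma}\label{ui}
Along a $\be$-regular sequence, for every fixed $\la>0$,
\[
\limsup\ \sup_{\tau\le8t}\E e^{\la|Z(\tau)|/U}<\infty .
\]
\end{lemma}

\begin{proof}
Fix $K\ge192$. For $\tau\ge K$, Lemma~\ref{energy} gives
\[
\PP\big(|Z(\tau)|>C(192/K)^\be U(K+x)\big)\le2e^{-x}.
\]
This suffices when $K$ is large in terms of $\la$. For $\tau<K$ we have
$\|Z(\tau)\|\le\sigma(K)=o(U)$.
\end{proof}

\begin{lemma}\label{wander}
Let $(t,U)$ be $\be$-regular and $z\ge1$. With probability at least
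$1-Ce^{-z}$, every path $f$ over $[0,t]$ with $H(f)\ge-zU$ satisfies
\begin{equation}\label{holder}
|y_f(x)-y_f(x')|\le C\sqrt z\,W\big(|x-x'|/t\big)^{\be/2}
\qquad(x,x'\in[0,t]),
\end{equation}
and $f^*$ is such a path.
\end{lemma}

\begin{proof}
The last assertion fails with probability at most $2e^{-z}$. Put
$r=|x-x'|/t$. All slopes of $f$ lie in $[0,t]$, so the left side of
\eqref{holder} is at most $t^2r$. This settles the cases $t<32$,
$z>t/U$ and $r<1/t$, which we now exclude.

Apply Lemma~\ref{energy}, with $z+K$ in place of $x$, to all powers of
two $K\in[32,t]$. Outside an event of probability $Ce^{-z}$, all the
paths in question satisfy $\En_K(f)\le CzK^{1-\be}U$. By monotonicity
this holds for the powers of two below $32$ as well. With $\ell=t/K$,
Lemma~\ref{cost} gives for each pair $(s_{j-1},s_j)$
\[
\ell\rho\le C\big(\ell^{3/2}\En_K^{1/2}+\ell\En_K\big)
\le C\sqrt z\,WK^{-\be},
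\]
where we used $z\le t/U$.

Let $y_K$ be the piecewise linear interpolation of $y_f$ at the
multiples of $t/K$. The second difference of $y_f$ at such a point
equals $\ell(B+A)$, with $B$ taken from the pair on its left and $A$
from the pair on its right. Hence
$\sup|y_K-y_{K/2}|\le C\sqrt z\,WK^{-\be}$. For the largest $K$ we have
$\ell\le2$. As $f$ stays in the triangles of its pairs,
$\sup|y_f-y_K|\le C(1+\max\rho)$ for this $K$. Summing up,
\[
\sup|y_f-y_K|\le C\sqrt z\,WK^{-\be}
\]
for all powers of two $K\le t$. Since $y_1=0$, we get
$\sup|y_f|\le C\sqrt z\,W$. So the left side of \eqref{holder} is at
most $C\sqrt z\,W(K^{-\be}+Kr)$. Take $K$ of order $r^{-1/2}$.
\end{proof}

\section{Expectation}\label{expect}

At a sharp scale $Z(t)$ has size $U$. We show that this cannot be caused
by the expectation alone.

\begin{prop}\label{nondeg}
Along a sharp $\be$-regular sequence, no subsequence of $Z(t)/U$
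converges in probability to a constant.
\end{prop}

\begin{proof}
Suppose that $Z(t)/U\to-a$ in probability. By superadditivity
$\E Z(t)\le0$, so Lemma~\ref{ui} gives $a\ge0$. If $a=0$, the same lemma
gives $\|Z(t)\|=o(U)$, contrary to sharpness. Thus $a>0$.

Let $M$ be a large constant, and put $\ell=t/M$, $u=(24/M)^\be U$ and
$m=t-3\ell$. Use the cells belonging to $\ell$ and $u$ at the abscissae
$0,m,2m,\dots$. For $\la\ge1$ and a given first cell, let
\[
\Sigma=\sum_{\text{second cells}}\E\exp\Big(\frac\la U\sup H(s,s')\Big).
\]
We claim that $M$ and $\la$ can be fixed so that eventually
$\Sigma\le1/2$ for every first cell.

By \eqref{back}, a term of $\Sigma$ is at most
$2e^{C\la u/U}\E e^{\la H(s_-,s_+)/U}$. Fix $M$ so that $Cu/U\le a/2$.
The pair $(s_-,s_+)$ has horizontal length $t-\ell$. Denote its values
of $\tau$ and $Q$ by $\tau_0$ and $Q_0$. By \eqref{rhoext} and
Lemma~\ref{cost},
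\[
Q_0\ge c(d-1)_+v^2/t\ge c(d-1)_+U/M^2 .
\]
Use Lemma~\ref{ui} if $\tau_0\le8t$, and Lemma~\ref{cost} otherwise. In
both cases the term is eventually at most
$C_\la\exp(-c(d-1)_+/M^2)$, with $C_\la$ independent of the cells and of
$t$. By \eqref{count}, the terms with $d>k$ contribute at most $1/4$ if
$k=k(M,\la)$ is large.

For $d\le k$ we have $|\tau_0-(t-\ell)|\le Ckv=o(t)$, so eventually
$0\le t-\tau_0\le2\ell$. Superadditivity, independence and Jensen's
inequality give
\[
\E e^{\la Z(\tau_0)/U}\le e^{\la u/U}\,\E e^{\la Z(t)/U}
=e^{\la u/U}\big(e^{-\la a}+o(1)\big).
\]
We may assume $u/U\le a/4$. By \eqref{count}, these terms contribute at
most $CM^5e^{-\la a/4}+o(1)$. A large $\la$ proves the claim.

Fix a member of the sequence for which the claim holds. Summing over
sequences of cells gives $\E e^{\la Z(jm)/U}\le2^{-j}$ for every $j$.
Then $\E Z(jm)\le-j(U/\la)\log2$, which contradicts \eqref{sublin} as
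$j\to\infty$.
\end{proof}

\section{Concentration}\label{conc}

The aim of this section is the following statement.

\begin{prop}\label{power}
There is $\be<1/2$ such that $\sigma(t)=O(t^\be)$.
\end{prop}

Here is the plan. If the proposition fails, then at suitable scales the
Efron--Stein sum for $Z(t)/U$ stays bounded, however thin the slabs are.
The variance must then come from thin slabs acting in isolation. But
such a slab has little effect, because the chain could as well cross it
at a different height.

Along a $\be$-regular sequence put $F=Z(t)/U$. A {\sl $K$-slab} is one
of the $K$ equal parts of $[0,t]$, where $K\ge32$ is a fixed power of
two. For a slab $J$, let $\Pi_J=\Pi\cap J$, and let $F^J$ be the value
of $F$ after $\Pi_J$ is replaced by an independent copy.

\begin{lemma}\label{resample}
Let $u=\sigma(24t/K)$. With the sum taken over the $K$-slabs,
\[
\sum_J\E(F-F^J)^4\le CK(u/U)^4+o(1),
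\]
where $C$ is absolute.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the event that all $K$ pairs of cells of $f^*$ are
near. Since $v=o(\ell)$, its complement eventually implies
$\En_K(f^*)\ge c\ell$. So $\PP(\mathcal N)\to1$ by Lemma~\ref{energy},
and by Lemma~\ref{ui} the complement contributes $o(1)$.

Let $J$ be the $j$th slab. Keep $f^*$ outside $J$, and join $s_{j-1}$ to
$s_j$ optimally through the new points. On $\mathcal N$ this gives
\[
U(F-F^J)\le uV_j+|Z'(s_{j-1},s_j)|,
\]
where $Z'$ refers to the new points. Given $\Pi$, the last term has norm
at most $u$, because $\tau(s_{j-1},s_j)\le2\ell$. As $F-F^J$ is
symmetric, Lemma~\ref{animal} completes the proof.
\end{proof}

Let $I$ be $[0,t]$ or a fixed dyadic part of it. For large $K_0$, remove
the first and last $K_0$-slabs from $I$, and call the rest $I^\circ$.
Form $\Pi^h$ from $\Pi$ by raising all points of $I^\circ$ by $hW$ and
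resampling the two removed slabs. This is again a Poisson process of
intensity one. Put $F^h=F(\Pi^h)$.

\begin{lemma}\label{shift}
For every $\eps>0$ there are $K_0$ and $h_0>0$ such that
$\limsup\|F-F^h\|_2\le\eps$ for each $h\in[0,h_0]$.
\end{lemma}

\begin{proof}
Let $\ell=t/K_0$ and $u=\sigma(24\ell)$, and work on the event
$\mathcal N$ for $K_0$. Keep $f^*$ outside $I$, raise it by $hW$ over
$I^\circ$, and reconnect optimally in the two resampled slabs. In each
of these slabs $A$ and $B$ change by $\pm hW/\ell=o(\ell)$, and $A+B$
does not change. So the new pair is admissible. By Lemma~\ref{cost},
$\tau$ changes by at most
\[
C\Big(\rho+\frac{hW}\ell\Big)\frac{hW}{\ell^2}
\le C\big(hK_0^{3/2}\sqrt{QU}+h^2K_0^3U\big).
\]
The number of points lost in the slab is at most $\ka$ times this
amount, plus $uV_j+|Z'|$. Lemmas~\ref{energy}, \ref{animal} and~\ref{ui}
give
\[
\E(F-F^h)_+\le C\big(K_0^{-\be}\log K_0+hK_0^2+h^2K_0^3\big)+o(1).
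\]
Since $F$ and $F^h$ have the same law, $\E|F-F^h|=2\E(F-F^h)_+$. Also
$\|F-F^h\|_4\le C$. Choose first $K_0$, then $h_0$, and interpolate
between $L^1$ and $L^4$.
\end{proof}

Let $\E_0$ and $\PP_0$ denote conditioning on the points outside $I$.
For a square integrable function $G$ of $\Pi$ put
\[
P_{I,K}G=\sum_{J\subset I}\big(\E_0[G\mid\Pi_J]-\E_0G\big),
\]
where $J$ runs over the $K$-slabs in $I$. The summands are mutually
orthogonal projections of $G$.

\begin{lemma}\label{isolated}
Suppose that along a $\be$-regular sequence, for every $K$,
\begin{equation}\label{fourth}
\limsup\sum_J\E(F-F^J)^4\le C/K .
\end{equation}
Then $\lim_{K\to\infty}\limsup\|P_{I,K}F\|_2=0$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ and an integer $N\ge1$. Take $K_0,h_0$ from
Lemma~\ref{shift}, and put
\[
h=h_0/N,\qquad G=\frac1N\sum_{i=1}^N\E[F^{ih}\mid\Pi].
\]
Then $\limsup\|F-G\|_2\le\eps$. Since $P_{I,K}$ is a contraction, it is
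enough to prove that
\begin{equation}\label{goal}
\limsup_{K\to\infty}\ \limsup\|P_{I,K}G\|_2^2\le CN^{-1/2}.
\end{equation}

Let $K\ge K_0$. The function $G$ does not depend on the points in
$I\setminus I^\circ$, so only slabs $J\subset I^\circ$ contribute. Fix
such a $J$. Until \eqref{onej} we condition on the points outside $I$,
and all norms are conditional ones. Write $\Phi(\Pi_J)=\E_0[F\mid\Pi_J]$.
Then
\[
\E_0[G\mid\Pi_J]=\frac1N\sum_{i=1}^N\Phi\big(\Pi_J+(0,ihW)\big).
\]
Cut $J$ into the bands
\[
R_k=\{(x,x^2/2+y):x\in J,\ khW\le y<(k+1)hW\},\qquad k\in\mathbb Z.
\]
Let $\Delta_k$ denote the value of a function minus its value after the
points in $R_k$ are replaced by those of an independent copy $\Pi_J'$.
Put $a_k=\|\Delta_k\Phi\|_2$. The translations above permute the bands.
So the Efron--Stein inequality gives
\begin{equation}\label{es}
\big\|\E_0[G\mid\Pi_J]-\E_0G\big\|_2^2
\le\sum_k\Big(\frac1N\sum_{i=1}^Na_{k+i}\Big)^2 .
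\end{equation}

Put $m_J=\|F-F^J\|_4$. Comparing both terms of $\Delta_kF$ with the same
$F^J$, formed with a third independent copy of $\Pi_J$, shows that
$\|\Delta_kF\|_4\le2m_J$. Moreover, $\Delta_kF>0$ is possible only on
the event $E_k$ that $f^*$ meets $R_k$. We have
$\Delta_k\Phi=\E_0[\Delta_kF\mid\Pi_J,\Pi_J']$, and exchanging the old
and new points in $R_k$ reverses the sign of $\Delta_kF$. Hence, by
H\"older's inequality,
\[
a_k\le2\big\|\E_0[\,|\Delta_kF|\mathbf 1_{E_k}\mid\Pi_J,\Pi_J']\big\|_2
\le4m_J\big\|\PP_0(E_k\mid\Pi_J)\big\|_3^{3/4}.
\]

Next we use that a typical thin slab says little about the height of
$f^*$. Let $K_1$ be a power of two of order $\sqrt K$, and let $x_J$ be
the left end of the $K_1$-slab containing $J$. Let $E_k'$ be the event
$(k-1)hW\le y_{f^*}(x_J)<(k+2)hW$. Put
\[
\pi_k=\PP_0(E_k'),\qquad
r_{J,k}=\big\|\PP_0(E_k'\mid\Pi_J)-\pi_k\big\|_3
+\PP_0(E_k\setminus E_k')^{1/3}.
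\]
Then $\sum_k\pi_k=3$ and $a_k\le4m_J(\pi_k^{3/4}+r_{J,k}^{3/4})$. By
concavity,
\[
\sum_k\Big(\frac1N\sum_i\pi_{k+i}^{3/4}\Big)^2
\le\sum_k\Big(\frac1N\sum_i\pi_{k+i}\Big)^{3/2}\le3\sqrt{3/N}.
\]
So \eqref{es} gives
\begin{equation}\label{onej}
\big\|\E_0[G\mid\Pi_J]-\E_0G\big\|_2^2
\le Cm_J^2\Big(N^{-1/2}+\sum_kr_{J,k}^{3/2}\Big).
\end{equation}

Take expectations and sum over $J\subset I^\circ$. By the
Cauchy--Schwarz inequality and \eqref{fourth}, eventually
\[
\|P_{I,K}G\|_2^2\le C\Big(N^{-1/2}+\sum_kq_k^{1/2}\Big),\qquad
q_k=\frac1K\sum_J\E r_{J,k}^3 .
\]
For the slabs $J$ in one $K_1$-slab the event $E_k'$ is the same. The
variables $\PP_0(E_k'\mid\Pi_J)-\pi_k$ are mutually orthogonal
projections of its indicator, and they are bounded by $1$. So their
third absolute moments add up to at most $1$. By Lemma~\ref{wander},
\[
\PP(E_k\setminus E_k')\le Ce^{-ch^2K_1^\be},\qquad
\PP(E_k\cup E_k')\le Ce^{-ch^2(|k|-2)_+^2}.
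\]
Therefore
\[
q_k\le C\min\Big(\frac{K_1}K+e^{-ch^2K_1^\be},\
e^{-ch^2(|k|-2)_+^2}\Big).
\]
Thus $\sum_kq_k^{1/2}\to0$ as $K\to\infty$, uniformly along the
sequence. This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{power}]
Suppose that $\sigma(t)/t^\be$ is unbounded for every $\be<1/2$. By
Lemma~\ref{records}, for each $k\ge4$ there is a $(1/2-1/k)$-regular
pair with $t\ge k$ and $\|Z(t)\|\ge U/2$. These pairs form a sharp
$1/4$-regular sequence, along which
\[
\limsup\,\sigma(24t/K)/U\le\sqrt{24/K}
\]
for every $K$. So Lemma~\ref{resample} gives \eqref{fourth}. By the
Cauchy--Schwarz inequality, the sums
\[
\mathcal I(K)=\frac12\sum_J\E(F-F^J)^2
\]
satisfy $\limsup\mathcal I(K)\le C$, with $C$ independent of $K$. Pass
to a subsequence along which $\mathcal I(K)$ converges for every $K$,
and call the limit $\mathcal I_\infty(K)$.

Let $K'>K$. Write $F-\E F=\sum_{S\ne\emptyset}F_S$ for the orthogonal
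(Hoeffding) decomposition with respect to the independent contents of
the $K'$-slabs. Here $S$ runs over sets of $K'$-slabs. Let $\nu(S)$ be
the number of $K$-slabs that contain a member of $S$. Then
\[
\mathcal I(K')=\sum_S|S|\,\|F_S\|_2^2,\qquad
\mathcal I(K)=\sum_S\nu(S)\,\|F_S\|_2^2 .
\]
In particular, $\mathcal I_\infty(K)$ increases to a finite limit
$\mathcal I_*$. For a $K$-slab $I$, the projection $P_{I,K'}F$ is the
sum of those $F_S$ for which $S$ has exactly one member in $I$. Every
non-empty $S$ either has this property for some $I$, or satisfies
$|S|\ge\nu(S)+1$. Hence
\[
\Var F\le\mathcal I(K')-\mathcal I(K)+\sum_I\|P_{I,K'}F\|_2^2 .
\]
Take the limit along the sequence, and then let $K'\to\infty$. By
Lemma~\ref{isolated},
$\limsup\Var F\le\mathcal I_*-\mathcal I_\infty(K)$. Since $K$ is
arbitrary, $\Var F\to0$. As $|\E F|\le1$, a subsequence of $F$ converges
to a constant. This contradicts Proposition~\ref{nondeg}.
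\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and of \eqref{tails}]
Put $\chi=\limsup_{t\to\infty}\log\sigma(t)/\log t$. By
Proposition~\ref{power}, $\chi<1/2$. If $\theta'>\chi/3$, then
\eqref{transfer} gives \eqref{tails} for large $n$. The remaining $n$
are covered by increasing $C$. This proves Theorem~\ref{main} and shows
that $\theta\le\chi/3$.

If $0<\be<\chi$, take a sharp $\be$-regular sequence and put
$n=\lfloor t^3/8\rfloor$. By Proposition~\ref{nondeg} and
\eqref{couple}, a subsequence of $(L_n-\ka t)/U$ has a non-constant
limit in distribution. Along it $\Var L_n\ge cU^2\ge ct^{2\be}$. Hence
\begin{equation}\label{chi}
\chi=3\theta,
\end{equation}
and \eqref{tails} holds for every $\theta'>\theta$.
\end{proof}

\section{Limit shape}\label{lshape}

The triangle of the paths over $[0,t]$ has vertices $(0,0)$, $(t/2,0)$
and $(t,t^2/2)$. The affine map onto $T$ takes the graph of $x^2/2$ to
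$\Gamma$. After dividing the coordinates by $t$ and $t^2$, all paths
have slopes in $[0,1]$. So the Hausdorff distance from $\Gamma$ of the
image of a path $f$ is comparable to $t^{-2}\sup|y_f|$, with constants
depending only on $T$.

\begin{proof}[Proof of Theorem~\ref{shape}]
Let $\be=3\theta'$ and $t=2n^{1/3}$. By \eqref{chi}, the pair $(t,U)$
with $U=Ct^\be$ is $\be$-regular, and $W/t^2$ has order
$n^{\theta'/2-1/6}$. Use the coupling of Section~\ref{prelim}. The event
$N\ge n$ is independent of $X_n$ and has probability at least $c$. On
it, every longest chain of $X_n$ gives a path with $H(f)\ge L_n-\ka t$.
So Lemma~\ref{wander} and \eqref{transfer} yield
\[
\PP\big(D_n>C\sqrt z\,W/t^2\big)\le\PP(L_n-\ka t<-zU)+Ce^{-z}\le Ce^{-z}
\]
for $z\ge1$. This is \eqref{dist}.

Suppose now that $\theta>0$ and $\zeta<\theta/2-1/6$. Choose
$0<\be<3\theta$ with $\zeta<(\be-1)/6$, and take a sharp $\be$-regular
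sequence along which $F=Z(t)/U$ converges in distribution, say to $\La$.
Put $n=\lfloor t^3/8\rfloor$. When $L_N=L_n$, the sets $X_N$ and $X_n$
have a longest chain in common. Since $W\ge t^{(3+\be)/2}$, it follows
from \eqref{couple} that, with probability tending to one, some optimal
path over $[0,t]$ has $\sup|y_f|=o(W)$.

Given $\eps>0$, apply Lemma~\ref{shift} with $I=[0,t]$ and $h=h_0$. Let
$\widetilde F$ be the maximum of $H(f)/U$ over the paths with
$\sup|y_f|\le hW/3$. With probability tending to one,
$F=\widetilde F(\Pi)$ and $F^h=\widetilde F(\Pi^h)$. The two variables
on the right are independent, because they use disjoint parts of $\Pi$.
So an independent copy $\La'$ of $\La$ satisfies
$\|\La-\La'\|_2\le\eps$. As $\eps$ is arbitrary, $\La$ is constant,
contrary to Proposition~\ref{nondeg}.
\end{proof}

\section{Limit laws}\label{laws}

If the longest chain is short, then the chains in many disjoint tubes
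are short at the same time. We first check that restricting to a tube is
cheap. For a $\be$-regular pair $(t,U)$, let $Z^\circ$ be the maximum of
$H(f)$ over the paths over $[0,t]$ with $\sup|y_f|\le W$.

\begin{lemma}\label{tube}
We have $\|(-Z^\circ)_+\|\le CU$.
\end{lemma}

\begin{proof}
Let $k\le t$ be a positive integer. Concatenate optimal paths between
the states $(jt/k,0,0)$. The pair $(t/k,k^{-\be}U)$ is $\be$-regular,
and its value of $W$ is at most $k^{-3/2}W$. By Lemma~\ref{wander}, some
piece leaves the tube $|y|\le W$ with probability at most $Cke^{-ck^3}$.
The values of $H$ on the pieces are independent and have norm at most
$U$. So their sum is below $-2kU$ with probability at most $e^{-k}$.
Thus $\PP(Z^\circ<-2kU)\le Ce^{-ck}$. For $k>t$ this probability is
zero, since the path $x^2/2$ has $H\ge-2t$.
\end{proof}

\begin{prop}\label{lower}
Along every $\be$-regular sequence and for every $x\ge0$,
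\[
\limsup\PP(Z(t)<-xU)\le C\exp\big(-cx^{3/(1-\be)}\big).
\]
\end{prop}

\begin{proof}
Let $p(x)$ be the supremum of the left side over all $\be$-regular
sequences. Then $p(x)\le2e^{-x}$. Let $x$ be large and fixed, and put
\[
r=16^{-1/\be},\quad K=\lfloor(c_1x)^{1/(1-\be)}\rfloor,\quad
N=\lfloor c_2K^2\rfloor,\quad w=K^{-(3+\be)/2}W,
\]
where $c_1,c_2$ are small constants. For $1\le i\le N$ consider the
states
\[
s_i=(rt,3iw,0),\qquad s_i'=((1-r)t,3iw,0).
\]

Cut $[rt,(1-r)t]$ into $K$ equal parts, of length $\ell$. The pair
$(\ell,K^{-\be}U)$ is eventually $\be$-regular, and its value of $W$ is
at most $w$. Apply Lemma~\ref{tube} to these $K$ independent parts, at
height $3iw$. With probability at least $1-e^{-K}$ there is a path from
$s_i$ to $s_i'$ in the tube $|y-3iw|\le w$ with
\[
H\ge-CK^{1-\be}U\ge-xU/2 .
\]
The $N$ tubes are disjoint. So all of them fail with probability at most
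$e^{-KN}$.

It remains to join $(0,0,0)$ to $s_i$ and $s_i'$ to $(t,0,0)$. These
$2N$ pairs have $\rho=o(t)$, so they are eventually admissible. By
Lemma~\ref{cost} they satisfy
\[
\ka Q\le\frac{C(Nw)^2}{(rt)^3}\le Cc_2^2K^{1-\be}U\le xU/8 .
\]
They also have $\tau=rt-Q$. So for each of them the pairs $(\tau,U/16)$
form a $\be$-regular sequence, and
$\limsup\PP(Z<-xU/8)\le p(2x)$. If none of these $2N$ events occurs and
some tube succeeds, then $Z(t)\ge-xU$.

Put $\gamma=3/(1-\be)$. For large $x$ we have $KN\ge cx^\gamma$ and
$2N\le x^5$. We have proved that
\[
p(x)\le\exp(-cx^\gamma)+x^5p(2x).
\]
Iterate this inequality. The remainder tends to zero because
$p(2^kx)\le2\exp(-2^kx)$. Therefore
\[
p(x)\le\sum_{k\ge0}(2^kx)^{5k}\exp\big(-c(2^kx)^\gamma\big)
\le C\exp(-c'x^\gamma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{law}]
We first show that (ii) implies (i). Since $L_n$ is an integer and $\La$
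is not constant, $\liminf b_n>0$. Put $b(t)=b_{\lfloor t^3/8\rfloor}$.
By \eqref{couple}, $Z(t)/b(t)$ converges in distribution to $\La$. So
there are $M$, $q>0$ and $t_0$ such that for all $t\ge t_0$,
\[
\PP(|Z(t)|>Mb(t))\le0.01,\qquad\PP(Z(t)>10Mb(t))\ge q.
\]
Fix $K$ with $(1-q)^{K/2}\le0.01$. For $t\ge t_0$ put $s_j=(jt,0,0)$ and
$b^*=\max_{1\le i\le K+2}b(it)$.

Call $j\in\{1,\dots,K\}$ {\sl ready} if $Z(s_0,s_j)\ge-Mb^*$, and
{\sl successful} if moreover $Z(s_j,s_{j+1})>10Mb(t)$. By Markov's
inequality, at least $K/2$ indices are ready with probability at least
$0.98$. Given the points to the left of $jt$, a ready index $j$ is
successful with probability at least $q$. So a successful index exists
with probability at least $0.97$. For the first successful $j$, we have
$Z(s_{j+1},s_{K+2})\ge-Mb^*$ with conditional probability at least
$0.99$. Hence, with positive probability,
\[
Mb^*\ge Z((K+2)t)\ge10Mb(t)-2Mb^* .
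\]
It follows that $b(it)\ge3b(t)$ for some $2\le i\le K+2$. Iterating, we
find $t_k\in[2^kt_0,(K+2)^kt_0]$ with $b(t_k)\ge3^kb(t_0)$. This is (i).

Now assume (i). As $\La$ is not constant, $\Var L_n\ge cb_n^2$ for large
$n$, so $\theta>0$. Given $\gamma<3/(1-3\theta)$, choose
$0<\be<3\theta$ with $\gamma<3/(1-\be)$. By \eqref{chi} and
Lemma~\ref{records} there is a sharp $\be$-regular sequence. Along a
subsequence, $Z(t)/U$ converges in distribution to some $\La'$, which is
non-constant by Proposition~\ref{nondeg}. By Proposition~\ref{lower},
\[
\PP(\La'<-x)\le C\exp\big(-cx^{3/(1-\be)}\big).
\]
By \eqref{couple}, $\La'$ is also the limit of $(L_n-\ka t)/U$ with
$n=\lfloor t^3/8\rfloor$. The convergence of types theorem shows that
$\La$ has the law of $a\La'+b$ for some $a>0$ and some real $b$. The
tail bound for $\La$ follows.
\end{proof}

\end{document}
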